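\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title{Irrationality of Severi varieties of plane curves}
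\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Severi variety $V_{d,g}$ of irreducible plane curves of degree $d$ and geometric genus $g$ is known to be rational when $g\geq d^2/3$. We prove that, for $d$ large, it is not stably rational when $22\leq g\leq d^2/103$. In this range, the degree of any unirational parametrization is at least exponential in $d$. The proof uses the bad reduction of $V_{d,g}$. We build from a floor diagram a component of the reduction modulo $p$ that carries no free rational curves.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of the problem}
Let $V_{d,g}$ be the closure of the locus of irreducible nodal curves of geometric genus $g$ in the space of complex plane curves of degree $d$. By a theorem of Harris \cite{Har}, it is an irreducible variety of dimension $3d+g-1$. Its general member has $\delta=\binom{d-1}{2}-g$ nodes.

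This paper concerns a question that goes back to Severi's work on moduli of curves: for which $d$ and $g$ is $V_{d,g}$ rational? We refer to \cite{Ver} for the history. The answer is known at both ends of the range of $g$.

Suppose that $3\delta\leq d(d+3)/2$ and $(d,\delta)\neq(6,9)$. Then the nodes can be placed at general points of the plane \cite{AC,Tre}. So $V_{d,g}$ is birational to a projective bundle over $\operatorname{Sym}^\delta\pp^2$, and is rational. The inequality can be written as
$$g\geq (d^2-6d+3)/3 .$$

Suppose instead that the Brill--Noether number $3d-2g-6$ is non-negative. Then $V_{d,g}$ dominates $M_g$, which is of general type for $g\geq 22$ by \cite{HM,EH,FJP}. So $V_{d,g}$ is not unirational for $22\leq g\leq 3d/2-3$. This argument rests on slopes of effective divisors on $\overline{M}_g$. Fedorchuk \cite{Fed} bounded these slopes using linear sections of $V_{d,g}$, and Bakker and Grushevsky \cite{BG} have recently found their order of magnitude. For larger $g$, however, a divisor of small slope may contain the whole image of $V_{d,g}$. We know of no earlier irrationality result in which $g$ grows faster than linearly in $d$.

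Our main result shows that the classical bound has the correct order of magnitude.

\begin{thm}\label{main theorem}
There is an integer $d_0$ such that $V_{d,g}$ is not stably rational whenever
$$d\geq d_0 \quad\text{and}\quad 22\leq g\leq d^2/103 .$$
\end{thm}

\subsection{Notations and conventions}
The letter $p$ denotes a prime, and $\ff$ is an algebraic closure of $\ff_p$. We write $Y_1(11)$ for the fine moduli space of triples $(E,P^+,P^-)$, where $E$ has genus one and $P^--P^+$ has order $11$. Its compactification $X_1(11)$ has genus one. Valuations are normalized so that $p$ has valuation $1$. The \emph{thickness} of a node $\zeta\zeta'=q$ is the valuation of $q$. We put
$$n=3d+g-9=\dim V_{d,g}-\dim\PGL_3 .$$

\subsection{Parametrizations of the Severi variety}
We deduce Theorem \ref{main theorem} from a more precise statement.

\begin{thm}\label{index theorem}
There are integers $d_0$ and $p_0$ with the following property. Let $d\geq d_0$ and $22\leq g\leq d^2/103$, and let $p$ be a prime with $p_0\leq p\leq d/1000$. Then for every dominant rational map $\rho\colon\pp^M\dashrightarrow V_{d,g}$, every closed point of the generic fiber of $\rho$ has degree divisible by $p$.
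\end{thm}

Irrationality is usually proved by degenerating the variety. The Severi variety depends on no parameters, so it has no evident degenerations over $\cc$. It is, however, defined over $\mathbb{Q}$, and small primes can play the role of the missing parameter. As in Koll\'ar's work on hypersurfaces \cite{Kol95}, extended to stable rationality by Totaro \cite{Tot}, we look for a component of the reduction modulo $p$ that is not separably uniruled. We use only the generic point of this component, and so never have to study the singularities of $V_{d,g}$.

The component parameterizes plane curves that have collapsed onto a line, as in the recursion of Caporaso and Harris \cite{CH}. In the language of Brugall\'e and Mikhalkin \cite{BM}, such a limit consists of \emph{floors}, which cover the line, joined by \emph{elevators}, which are contracted. We give the floors and many of the elevators positive genus, so that their moduli cannot move along a free rational curve. Our elevators of genus one are the tails that appear in \cite{Fed} when a tacnode of order $w$ is a limit of $w-2$ nodes.

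The difficulty lies in the speeds at which the floors approach the line, since each speed contributes a rational parameter. Elevators of genus two tie the speeds to each other, by a mechanism related to Speyer's well-spacedness condition \cite{Spe}. One overall scale remains. To deal with it we insert an elevator of genus one and weight $11p$. At one particular scale, the $p$-torsion condition on this elevator turns into an Artin--Schreier equation, much as a Kummer cover does in \cite{SOS}. The last parameter then lies on a curve of positive genus.

\subsection{Structure of the paper}
Chapter \ref{specialization} contains the two specialization lemmas that we need. In Chapter \ref{degeneration}, we describe the limit curve in characteristic $p$. In Chapter \ref{local geometry}, we smooth it to a plane curve in characteristic $0$ and derive the Artin--Schreier equation. In Chapter \ref{calculation}, we study the residue field of the resulting valuation and prove Theorem \ref{index theorem}. The last chapter gives the applications, including Theorem \ref{main theorem}.

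\section{Remarks on specialization}\label{specialization}

Let $F$ be a finite extension of the fraction field of the Witt ring $W(\ff)$, with ring of integers $\cO_F$ and uniformizer $\pi$. Let $k\supset\ff$ be a separably closed field. Let $\cO\supset\cO_F$ be a complete discrete valuation ring with uniformizer $\pi$ and residue field $k$, and let $\cK$ be its fraction field.

\subsection{Limits of rational curves}
The first lemma is a form of the specialization of $R$-equivalence (cf.\ \cite{Kol04}).

\begin{lemma}\label{limit}
Let $Y$ be an $F$-variety of dimension $n>0$, and let $y\in Y(\cK)$. Let $K\subset\cK$ be the field of definition of $y$, and let $\kappa\subset k$ be the residue field of $K$. Assume that
\begin{enumerate}
\item $\kappa$ has transcendence degree $n$ over $\ff$;
\item $y$ is the image of a $\cK'$-point under a rational map $\pp^M_F\dashrightarrow Y$, where $[\cK':\cK]$ is finite and prime to $p$.
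\end{enumerate}
Then there is an $\ff$-homomorphism $\iota\colon\kappa\to k[s]_{(s)}$ that reduces to the inclusion at $s=0$ and whose image is not contained in $k$.
\end{lemma}

\begin{proof}
By (1), we have $K=F(Y)$. Lift a transcendence basis of $\kappa$ to $K$, and let $\cY\subset\pp^r_{\cO_F}$ be the normalization in $K$ of the resulting $\pp^n_{\cO_F}$. Then $y$ reduces to the generic point of a component $Y_0$ of the closed fiber of $\cY$, and $\ff(Y_0)=\kappa$. The residue field of $\cK'$ is $k$, because $k$ is separably closed and $[\cK':\cK]$ is prime to $p$.

Join the point in (2) to a general $F$-point of $\pp^M$ by a line. We obtain a map $f\colon\pp^1_{\cK'}\to\cY$ with $f(0)=y$ and $f(\infty)\in\cY(F)$. Write $f=\sum a_it^i$ with $a_i\in(\cK')^{r+1}$, and consider the Newton polygon given by the valuations of the vectors $a_i$. Every vertex determines a point of $\pp^r(k)$, namely the reduction of $[a_i]$. Every edge determines a morphism $\pp^1_k\to\cY$, obtained by rescaling $t$ and reducing. It sends $0$ and $\infty$ to the points determined by the left and right vertices of the edge.

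The first vertex gives the reduction of $y$, and the last gives an $\ff$-point. These differ, so some edge gives a non-constant morphism. The first such morphism sends $0$ to the reduction of $y$, and therefore maps into $Y_0$. We take $\iota$ to be the pullback of rational functions along it.
\end{proof}

\subsection{Constants}\label{constants}
Let $\iota$ be as in Lemma \ref{limit}, and suppose that $k$ is a separable closure of $\kappa$. By Hensel's lemma, $\iota$ extends uniquely to a homomorphism $k\to k[[s]]$ that is the identity at $s=0$. Set
$$k_0=\{a\in k\ :\ \iota(a)=a\}.$$
This is a separably closed field containing $\ff$, and $k_0\neq k$. We call an object \emph{constant} if it is defined over $k_0$. Note that $\iota(\kappa k_0)\subset k(s)$.

\begin{lemma}\label{constant lemma}
Let $T$ be a smooth projective variety over a subfield $k_1\subset k_0$, and let $t\in T(\kappa k_0)$. Then $t$ is constant in each of the following cases:
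\begin{enumerate}
\item[(a)] $T$ is a torsor under an abelian variety, or a curve of positive genus;
\item[(b)] $T$ has a non-zero pluricanonical form, $t$ maps to the generic point of $T$, and $k$ is separable over $k_1(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The point $\iota(t)$ defines a $k_1$-morphism $f\colon\pp^1_k\to T$ with $f(0)=t$. We must show that $f$ is a constant map. This is clear in case (a).

In case (b), every $k_1$-derivation of $k$ acts on $\pp^1_k$ and gives a global section of the pullback $f^*\Theta_T$ of the tangent bundle. By separability, these sections span the fiber at $0$. Hence $f^*\Theta_T$ is nef. If $f$ is not constant, then over $\overline{k}$ it is a power of Frobenius followed by a map $f'$ with non-zero differential. The bundle $f'^*\Theta_T$ is nef and contains $\cO_{\pp^1}(2)$, so $\deg f^*K_T<0$. This is impossible, because the pluricanonical form does not vanish at $t$.
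\end{proof}

\section{The degeneration and its floor diagram}\label{degeneration}

\subsection{Floor diagrams}
Fix integers $m\geq1$, $m'\geq0$ and $398\leq h\leq497$, and a prime $p$ with $17\leq p\leq m$. Put $N=12m+m'+1$. We consider floors numbered $0,\dots,N$ from top to bottom. Floor $j$ has genus $h_j$ and degree $r_j$, given by the following table.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c||c|c|c|c|c|}
\hline
 & $j=0$ & $1\leq j\leq 11m$ & $11m<j\leq 12m$ & $12m<j<N$ & $j=N$\\
\hline
$h_j$ & $198$ & $1$ & $24$ & $100$ & $h$\\
\hline
$r_j$ & $200$ & $2$ & $13$ & $100$ & $h-198$\\
\hline
\end{tabular}
\end{center}
For $1\leq j\leq N$, \emph{gap $j$} lies between floors $j-1$ and $j$. Its \emph{width} $W_j$ is defined by
$$W_1=200,\qquad W_{j+1}=W_j+r_j-h_j .$$
The widths increase in steps of $1$ up to $W_{j^*}=200+11m$, where $j^*=11m+1$. They then decrease in steps of $11$ to $200$, and stay there.

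An elevator has one upper end and one or two lower ends. Each end has a weight and is attached to a floor. We use the following elevators.
\begin{itemize}
\item A \emph{simple elevator} of weight $w$ in gap $j$ has its upper end on floor $j-1$ and its lower end on floor $j$, both of weight $w$. It is either \emph{rational} (genus $0$), \emph{elliptic} (genus $1$ and weight $11$), or \emph{wild} (genus $1$ and weight $11p$).
\item For $1\leq j\leq N-1$, the \emph{tie} $T_j$ has genus $2$. Its upper end has weight $39$ and lies on floor $j-1$. Its lower ends have weights $13$ and $26$, and lie on floors $j$ and $j+1$ respectively.
\end{itemize}

\begin{definition}\label{diagram}
A \emph{floor diagram} consists of the floors, the ties $T_1,\dots,T_{N-1}$, and a collection of simple elevators, such that:
\begin{enumerate}
\item There is exactly one wild elevator, and it lies in gap $j^*$. Gaps $1$ and $N$ contain no elliptic elevators.
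\item Every gap contains at least $12$ rational elevators. Their weights are distinct, at least $2$, and prime to $p$, and they include $2$ and $3$.
\item The weights in gap $j$ add up to $W_j$, where $T_i$ counts as $39$ in gap $i$ and as $26$ in gap $i+1$.
\end{enumerate}
\end{definition}

Let $\nu$ be the number of elevators, and let $b$ be the number of those of genus one. The floors and elevators are the vertices of a connected graph whose edges are the ends. It has $N+1+\nu$ vertices and $2\nu+N-1$ edges, so its first Betti number is $\nu-1$. We define the degree and the genus of the diagram by
\begin{align}
d&=\sum_{j\geq0}r_j=2+\sum_{j\geq1}h_j=35m+100m'+h+2,\label{degree}\\
g&=\sum_{j\geq0}h_j+b+2(N-1)+(\nu-1)=d+193+b+\nu+2N.\label{genus}
\end{align}

\begin{lemma}\label{numerics}
Let $d$ be sufficiently large, $3d/2-3<g\leq d^2/103$, and $17\leq p\leq d/1000$. Then there is a floor diagram of degree $d$ and genus $g$.
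\end{lemma}

\begin{proof}
Take $m=\lfloor(d-400)/35\rfloor$ if $g\geq7d$, and $m=\lceil d/1000\rceil$ otherwise. Then $m\geq p$, and \eqref{degree} determines $m'$ and $h$.

Put the wild elevator and at most $m-p$ elliptic elevators in gap $j^*$. Put at most $\lfloor(W_j-200)/11\rfloor$ elliptic elevators in every other gap $j$. Since $\sum(W_j-200)=66m^2$, the number $b$ can take every value from $1$ to $6m^2-O(m)$.

In each gap, a weight of at least $135$ is left for the rational elevators. We give them weights $2,3,\dots,11,w',w''$. Here $w''$ is the remainder, and $w'\in\{13,14\}$ is chosen so that $p\nmid w''$. In one gap we may also use a rational elevator of weight $12$. Let $i\in\{0,1\}$ be the number of these. Then $\nu=13N-1+b+i$, and \eqref{genus} becomes
$$g=d+192+15N+2b+i .$$
For the first choice of $m$, this takes all values from $6.2d$ to $12d^2/1225-O(d)$, and $12/1225>1/103$. For the second choice, $N\leq0.022d+O(1)$, so it takes all values from $1.4d$ to $7d$.
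\end{proof}

\subsection{The components}
The next lemma involves finitely many moduli spaces, independent of $d$ and $g$. It determines the constant $p_0$.

\begin{lemma}\label{blocks}
There is $p_0\geq17$ such that the following statements hold in every characteristic $p\geq p_0$.
\begin{enumerate}
\item Each of the following spaces has a smooth projective model with a non-zero pluricanonical form: $M_a$ for $24\leq a\leq497$, the space $M_{1,11}$, and the moduli space $R_2$ of pairs $(Z,\tau)$, where $Z$ has genus $2$ and $\tau\in\Pic^0(Z)$ has order $13$.
\item For $j\geq1$, the Hurwitz space of covers $x\colon C\to\pp^1$ of genus $h_j$ and degree $r_j$ maps dominantly and separably to the moduli space of curves, and its general member is given by a complete pencil. If $h_j=r_j=100$ and $C$ is general, the bundles $x^*\cO(1)$ form a family of dimension $98$.
\item Let $w_i\geq2$ be integers with $\sum w_i=200$, and let $P_i$ be general points on a general curve of genus $198$. Then $|\sum w_iP_i|$ is a base-point-free net. It maps the curve birationally onto its image, is immersive at the $P_i$, and separates them.
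\item With the same $w_i$, let $P_i$ be general points on a general cover $x$ of genus $h$ and degree $h-198$. Then $x^*\cO(1)(\sum w_iP_i)$ is non-special and has no base point at any $P_i$.
\item For general $(Z,\tau)\in R_2$, there are triples $(P,Q,Q')\in Z^3$ with $3P-Q-2Q'\sim\tau$ in which no two points are equal or conjugate. They form a smooth curve.
\end{enumerate}
\end{lemma}

\begin{proof}
By spreading out, it is enough to work in characteristic $0$.

(1) For $M_a$, see \cite{HM,EH}. The cusp form of weight $12$ gives a canonical form on a smooth projective model of $M_{1,11}$. The map $(Z,\tau)\mapsto\Pic^0(Z)/\langle\tau\rangle$ is dominant and generically finite onto the moduli space of $(1,13)$-polarized abelian surfaces. The latter has positive geometric genus by a theorem of Gritsenko \cite{Gri}.

(2) This is Brill--Noether theory, since $h_j/2+1\leq r_j\leq h_j+1$.

For (3) and (4), recall that if $A$ is a line bundle and the $P_i$ are general, then
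$$h^0\bigl(A(-\textstyle\sum a_iP_i)\bigr)=\max\bigl(0,\,h^0(A)-\sum a_i\bigr)\quad\text{for all }a_i\geq0 .$$
In (3), take $A=K_C$ and put $D=\sum w_iP_i$. We find $h^0(D)=3$ and $h^0(D-P_i-P_{i'})=1$ for all $i,i'$, equal or not. So the net has no base points, is immersive at the $P_i$, and separates them. The fiber through $P_i$ is contained in $D$, hence is a single reduced point, and the map is birational. In (4), take $A=K_C\otimes x^*\cO(-1)$, which has $199$ sections. We find that $x^*\cO(1)(D-P_i)$ is non-special for every $i$.

(5) The map $\mu\colon Z^3\to\Pic^0(Z)$, $(P,Q,Q')\mapsto3P-Q-2Q'$, is smooth wherever no two of the points are equal or conjugate. In particular it is surjective, and its fibers have dimension at least one. On each of the six surfaces where two of the points are equal or conjugate, $\mu$ has the form $(U,U')\mapsto aU+a'U'+cK_Z$ with $aa'\neq0$. This map is \'etale unless $U'$ is equal or conjugate to $U$. On each of these two curves, it is either finite or identically zero. Hence $\mu^{-1}(\tau)$ meets the six surfaces in finitely many points.
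\end{proof}

\subsection{The limit curve}\label{limit curve}
Fix $p\geq p_0$ and a floor diagram. We make the following choices over $\ff$, generically and independently of each other.
\begin{enumerate}
\item[(P1)] A curve $C_0$ of genus $198$, with a marked point $P_i$ for each end on floor $0$.
\item[(P2)] For $j\geq1$, a cover $x_j\colon C_j\to\pp^1$ of genus $h_j$ and degree $r_j$.
\item[(P3)] A position $\xi_e\in\mathbb{A}^1$ for each elevator $e$ that does not meet floor $0$.
\item[(P4)] A point $(Z_e,P^+,P^-)$ of $Y_1(11)$ for each elevator of genus one, and a pointed curve $(Z_e,P,Q,Q')$ as in Lemma \ref{blocks}(5) for each tie.
\item[(P5)] One more variable $u$.
\end{enumerate}
Let $k$ be a separable closure of the field generated by these choices, and let $k'\subset k$ be the separable closure of the field generated by (P1)--(P4). By \eqref{degree} and \eqref{genus}, the transcendence degree of $k$ is
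\begin{equation}\label{count}
591+\nu+\sum_{j\geq1}(2h_j+2r_j-2)+b+4(N-1)+1=4d+184+b+\nu+2N=n .
\end{equation}

By Lemma \ref{blocks}(3), the curve $C_0$ has a plane model of degree $200$ on which a line cuts out $\sum w_iP_i$, where the $w_i$ are the weights of the ends. Let $x_0\colon C_0\to\pp^1$ be the projection from a general point. It is \'etale at the $P_i$ and takes distinct finite values there. We choose $x_0$ over the separable closure of the field of moduli of $(C_0,P_i)$. For an elevator $e$ that meets floor $0$ at $P_i$, we put $\xi_e=x_0(P_i)$.

For each end of an elevator $e$ on a floor $j\geq1$, choose an \emph{attaching point} in $x_j^{-1}(\xi_e)$. The map $x_j$ is \'etale there. For a rational elevator, put $Z_e=(\pp^1,0,\infty)$. The first marked point of each $Z_e$ is its upper end. For a tie, the points $P,Q,Q'$ have weights $39,13,26$. Gluing the marked points to the attaching points, we obtain a nodal curve $X$ of genus $g$ over $k'$.

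Every $Z_e$ carries two rational functions defined over $k'$. The first, $\phi_e$, has a simple pole at each marked point and no other poles. The second, $\psi_e$, has a pole at the upper end and zeros at the lower ends, of orders equal to the weights, and no other zeros or poles.

On the floors, put $L_j=x_j^*\cO(1)$ and
$$A_j=L_j\Bigl(\sum_{\text{lower ends}}wP-\sum_{\text{upper ends}}wP\Bigr),$$
where the sums run over the attaching points on $C_j$. The bundle $A_0$ is trivial. By Definition \ref{diagram}(3), we have $\deg A_j=r_j+W_j-W_{j+1}=h_j$ for $0<j<N$.

\begin{lemma}\label{sections}
Every $A_j$ has a section $y_j$ over $k'$ that vanishes at no attaching point. Moreover, $H^1(A_j)=0$ for $j\geq1$.
\end{lemma}

\begin{proof}
This is clear for $j=0$, and is Lemma \ref{blocks}(4) for $j=N$. Let $0<j<N$, and let $P$ be an attaching point on $C_j$. It suffices to show that $A_j(-P)$ is a general line bundle of degree $h_j-1$, since such a bundle has no cohomology.

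Every attaching point occurs in $A_j(-P)$ with a non-zero coefficient. Adding a non-zero multiple of a moving point to a proper subvariety of the Jacobian raises its dimension, because the curve generates the Jacobian. Floor $1$ has at least $12$ attaching points that move freely, and the other floors have at least $24$. This is enough when $h_j$ is $1$ or $24$. When $h_j=100$, the bundle $L_j$ moves independently of the attaching points in a family of dimension $98$, and two moving points suffice.
\end{proof}

We trivialize $\cO(1)$ over $\mathbb{A}^1$ and regard $y_j$ as a rational function. It has a zero of order $w$ where an upper end is attached, and a pole of order $w$ where a lower end is attached. Let $\xi$ be the position of the wild elevator. Then $v=x_j-\xi$ is a local coordinate at each of its two attaching points. Define
$$\gamma^+=\frac{d}{dv}\log\bigl(v^{-11p}y_{j^*-1}\bigr)\Big|_{v=0},\qquad
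\gamma^-=\frac{d}{dv}\log\bigl(v^{11p}y_{j^*}\bigr)\Big|_{v=0}.$$

\begin{lemma}\label{gamma}
We have $\gamma^+\neq\gamma^-$.
\end{lemma}

\begin{proof}
Vary the position $\xi'$ of the rational elevator of weight $2$ in gap $j^*-1$. This does not affect $\gamma^-$. The function $y_{j^*-1}$ has a double pole at the attaching point $P'$ of this elevator. Since $C_{j^*-1}$ has genus one, $y_{j^*-1}$ has one zero apart from the attaching points, determined by the group law. Let $P'$ tend to the attaching point of the wild elevator. The extra zero stays away from this point, because the other attaching points are general. So $\gamma^+$ has a pole with principal part $2/(\xi'-\xi)$, and therefore depends on $\xi'$.
\end{proof}

\section{Local geometry of the Severi variety}\label{local geometry}

In this chapter, we smooth $X$ to a plane curve in characteristic $0$. Every node of $X$ comes from an end of an elevator $e$, and has a weight $w$. We denote its two branches by $Z^+$ and $Z^-$. At an upper end, $Z^+$ is the floor. At a lower end, $Z^+$ is the elevator.

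\subsection{The formal family}
Define rational numbers $H_1,\dots,H_N$ by
$$H_{j+1}=H_j/4,\qquad H_{j^*}=22p^2/(p-1).$$
Put $\ell_e=H_j/(2w)$ for a simple elevator of weight $w$ in gap $j$, and $\ell_e=H_j/52$ for the tie $T_j$. For the tie, we have $(39+13)\ell_e=H_j$ and $(39+26)\ell_e=H_j+H_{j+1}$. Hence there is a function $\alpha$ on the set of components of $X$ with $\alpha(C_j)=H_1+\dots+H_j$ and
\begin{equation}\label{heights}
\alpha(Z^-)-\alpha(Z^+)=w\ell_e
\end{equation}
at every node. It vanishes on $C_0$ and is positive elsewhere.

Let $F$, $\cO$ and $\cK$ be as in Chapter \ref{specialization}, with the residue field $k$ of Section \ref{limit curve}. We assume that $F$ contains a root of $p$ of sufficiently divisible order, and use it to define fractional powers of $p$. Put $\varpi=p^{1/(p-1)}$. For the wild elevator, $p^{\ell_e}=\varpi^p$.

Let $D_j$ be the zero divisor of $y_j$ as a section of $A_j$. Let $\bar u_e\in k^*$ be elements to be chosen below. Let $R$ be the complete local $\cO$-algebra that parameterizes deformations of the following data: the covers $x_j$, the positions $\xi_e$, the pointed curves $Z_e$, the divisors $D_j$, and units $u_e$ reducing to $\bar u_e$. All these deformations are unobstructed, so $R$ is a power series ring over $\cO$. The attaching points deform together with $x_j$ and $\xi_e$. We choose lifts of the functions $\phi_e$ to $R$, which is possible because their polar divisors are non-special.

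At each node, we have the coordinate $v=x_j-\xi_e$ on the floor and the coordinate $z=1/\phi_e$ on the elevator. We glue the deformed components by the equations
$$vz=\lambda_e,\qquad \lambda_e:=p^{\ell_e}u_e .$$
By formal patching \cite{HS}, this gives a flat projective curve $\cC\to\spec R$ with closed fiber $X$. As for admissible covers \cite[\S4]{HM}, the maps $x_j$ on the floors and $\xi_e+\lambda_e\phi_e$ on the elevators glue to a morphism $x\colon\cC\to\pp^1_R$ of degree $d$.

We define an effective Cartier divisor $B$ on $\cC$. Along the smooth part of a component $Z$, its equation is $p^{\alpha(Z)}$. At a node, let $\zeta_\pm\in\{v,z\}$ be the coordinate on $Z^\pm$. There the equation of $B$ is
$$p^{\alpha(Z^+)}\zeta_+^{w}=p^{\alpha(Z^-)}u_e^w\zeta_-^{-w},$$
where we have used \eqref{heights}. Set
$$\cM=x^*\cO(1)\Bigl(-B-\sum D_j\Bigr).$$
We look for a point of $\spec R$ over which $\cM$ is trivial.

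The bundle $\cM$ is trivial on each component $Z$ of $X$, with generator $y_j$ or $\psi_e$. Multiply these generators by scalars $c_Z$, with $c_{C_0}=1$. They glue to a generator of $\cM|_X$ if and only if at every node
\begin{equation}\label{gluing}
c_{Z^-}\,a^-=\bar u_e^{\,w}\,c_{Z^+}\,a^+ .
\end{equation}
Here $a^\pm\in k'^*$ is the leading coefficient of the generator on $Z^\pm$ in the coordinate $\zeta_\pm$.

For the wild elevator, we set $\bar u_e=u$. Then \eqref{gluing} is a system of $2\nu+N-1$ monomial equations in the $2\nu+N-1$ remaining unknowns $c_Z$ and $\bar u_e$.

\begin{lemma}\label{torus}
The matrix of exponents of this system is invertible modulo $p$.
\end{lemma}

\begin{proof}
Suppose that $\dot c_{Z^-}-\dot c_{Z^+}=w\dot u_e$ in $\ff_p$ at every node, with $\dot c_{C_0}=0$ and with $\dot u_e=0$ for the wild elevator. Put $\Delta_j=\dot c_{C_j}-\dot c_{C_{j-1}}$. The wild elevator gives $\Delta_{j^*}=0$. The tie $T_j$ gives $\Delta_j=52\dot u_e$ and $\Delta_{j+1}=13\dot u_e$. So all $\Delta_j$ vanish, and $\dot u_e=0$ for the ties. Every other elevator gives $2w\dot u_e=0$ with $p\nmid2w$. Hence all $\dot u_e$ and all $\dot c_Z$ vanish.
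\end{proof}

Since $k$ is separably closed, \eqref{gluing} has a solution in $k$, and we fix one. Then $\cM|_X$ is trivial. The Picard scheme of $\cC$ is smooth of relative dimension $g$. So the locus where $\cM$ is trivial is cut out in $\spec R$ by $g$ equations.

\subsection{Reduction to one equation}
Write $(E,P^+,P^-)$ for the wild elevator. The linear part of our $g$ equations is a map
$$\sigma\colon\bigl(\text{tangent space of }R/\pi\bigr)\longrightarrow H^1(X,\cO_X).$$

\begin{lemma}\label{rank}
The tangent vectors that leave $(E,P^+,P^-)$ undeformed map onto the kernel of $H^1(X,\cO_X)\to H^1(E,\cO_E)$.
\end{lemma}

\begin{proof}
They clearly map into the kernel. If $\Gamma$ is the dual graph of $X$, we have an exact sequence
$$0\to H^1(\Gamma,k)\to H^1(X,\cO_X)\to\bigoplus_ZH^1(Z,\cO_Z)\to0 .$$
Modulo $\pi$, varying the $u_e$ changes only the gluing of $\cM$ at the nodes. By Lemma \ref{torus}, these variations span $H^1(\Gamma,k)$.

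Moving the marked points on an elevator $Z_e\neq E$ spans $H^1(Z_e,\cO)$, because the weights are prime to $p$ and the points of a tie are pairwise non-conjugate. For $j\geq1$, moving $D_j$ spans $H^1(C_j,\cO)$, because $H^1(A_j)=0$. None of these variations affects the other summands. Finally, $H^1(L_0)=0$, so $x_0$ follows any deformation of $L_0$ on the fixed pointed curve $C_0$. These variations map onto $H^1(C_0,\cO)$.
\end{proof}

Lift $(E,P^+,P^-)$ to a point of $Y_1(11)(\cO)$, and take $P^+$ as the origin. Let $\epsilon$ be a parameter on the formal group of $E$ whose reduction is defined over $k'$. By Lemma \ref{rank}, there is a quotient $\cO[[t_1,\dots,t_{g-1},\epsilon]]$ of $R$ with two properties. The wild elevator over it is $(E,P^+,P^-+\epsilon)$, and $\sigma$ is injective on the span of the $\partial/\partial t_i$.

By the implicit function theorem, $g-1$ of our equations express the $t_i$ as power series in $\epsilon$. The locus where $\cM$ is trivial thus becomes
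$$\spec\cO[[\epsilon]]/(G)$$
for a single power series $G$.

Modulo $\pi$, the curve $E$ is a component of every fiber, and the restriction of $\cM$ to it is trivial exactly when $[11p](\epsilon)=0$. The remaining $g-1$ conditions are \'etale in the $t_i$. Since $E$ is generic, it is ordinary. Therefore
\begin{equation}\label{mod pi}
(G,\pi)=([11p](\epsilon),\pi)=(\epsilon^p,\pi).
\end{equation}

\subsection{Geometry at the wild elevator}
Let $\m=(\pi,\epsilon)\subset\cO[[\epsilon]]$. Let $\phi$ and $\lambda$ be the function $\phi_e$ and the parameter $\lambda_e$ of the wild elevator, and let $\omega$ be the invariant differential on $E$ equal to $d\epsilon$ at the origin. By Lemma \ref{gamma}, the element
$$c=(\gamma^+-\gamma^-)\Res_{P^+}(\phi\,\omega)\in k'$$
is non-zero.

\begin{lemma}\label{first order}
In the ring $S=\cO[[\epsilon]]/(G,\lambda\m)$, we have $[11p](\epsilon)=c\lambda$.
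\end{lemma}

\begin{proof}
Put $w=11p$ and $Q=P^-+\epsilon$. Over $S$, the bundle $\cM$ has a generator. On $E_S\smallsetminus\{P^+,Q\}$, it is the equation of $B$ times an invertible function $\Psi$. At the two nodes, it is the equation of $B$ times a unit of $S[[v,z]]/(vz-\lambda)$. Therefore the Laurent expansions of $\Psi$ at $P^+$ and $Q$ have the form
$$z^{-w}U^+(z,\lambda/z)\quad\text{and}\quad z^{w}U^-(z,\lambda/z),$$
for units $U^\pm(z,v)$. Modulo $\m$, the series $U^+(0,v)$ is proportional to $v^{-w}y_{j^*-1}$, and $U^-(0,v)$ is proportional to $v^{w}y_{j^*}$. Since $\lambda\m=0$, and in particular $\lambda^2=0$, we get
$$U^\pm(z,\lambda/z)=\frac{z+\gamma^\pm\lambda}{z}\cdot\bigl(\text{a unit of }S[[z]]\bigr).$$
So $\Psi$ is a meromorphic function on $E_S$ with divisor
$$w(Q-P^+)+(P_1-P^+)+(Q_1-Q),$$
where $P_1$ and $Q_1$ are the sections $z=-\gamma^+\lambda$ and $z=-\gamma^-\lambda$. By Abel's theorem, this divisor sums to zero in $E(S)$. In the parameter $\epsilon$, its three terms are
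$$[w](\epsilon),\qquad-\gamma^+\lambda\Res_{P^+}(\phi\,\omega),\qquad-\gamma^-\lambda\Res_{Q}(\phi\,\omega).$$
The two residues add up to zero, and the lemma follows.
\end{proof}

Let $\beta\in k'^*$ be the coefficient of $\epsilon^p$ in the reduction of $[11p](\epsilon)$.

\begin{proposition}\label{smoothing}
There is a local $\cO$-homomorphism $R\to\cO$ over which $\cM$ is trivial, such that $\epsilon$ is divisible by $\varpi$ and the residue $\eta\in k$ of $\epsilon/\varpi$ satisfies
\begin{equation}\label{artin-schreier}
\beta\eta^p+11\eta=cu .
\end{equation}
The generic fiber of the resulting family is a smooth curve $C$ of genus $g$ over $\cK$. It has a map $f\colon C\to\pp^2$ of degree $d$ that is birational onto its image and satisfies $f^*\cO(1)=x^*\cO(1)$.
\end{proposition}

\begin{proof}
By Lemma \ref{first order}, there is $\mu\in\cO[[\epsilon]]$ with residue $cu$ such that $[11p](\epsilon)-\varpi^p\mu$ is a multiple of $G$. By \eqref{mod pi}, it is a unit multiple. The coefficients of $\epsilon^i$ in $[11p](\epsilon)$ are divisible by $p=\varpi^{p-1}$ for $i<p$, and the linear coefficient is $11p$. Substitute $\epsilon=\varpi\eta$ and divide by $\varpi^p$. The resulting equation reduces to \eqref{artin-schreier}. This has simple roots in $k$, so Hensel's lemma gives a solution in $\cO$.

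The generic fiber is smooth, because all $\lambda_e$ are non-zero. A generator of $\cM$ gives a section $y$ of $x^*\cO(1)$, and $f=(x,y)$ is a morphism from the total space to $\pp^2_{\cO}$. On $C_0$, it is the birational map of Lemma \ref{blocks}(3). It sends every other component of $X$ into the line $y=0$. So the cycle $f_*[X]$ has a component of multiplicity one, and $f_*[C]$ cannot be a multiple of another cycle.
\end{proof}

\section{Calculation of the residue field}\label{calculation}

Let $X'$ be the stable reduction of $C$. It is obtained from $X$ by contracting each rational elevator to a node with smoothing parameter $\lambda_e^2$.

The curve $X'$ has no automorphisms. Indeed, its components have independent generic moduli, so an automorphism preserves each of them. It therefore fixes all ends of the elevators of positive genus. Every component is rigid once these points are fixed. For a tie, this is because three Weierstrass points would give $2\tau=0$.

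Thus $(C,f^*\cO(1))$ is a $\cK$-point of the universal Picard variety over the automorphism-free locus of $M_{g,F}$. Let $K\subset\cK$ be its field of definition, let $\cO_K=\cO\cap K$, and let $\kappa\subset k$ be the residue field of $\cO_K$. The stable model of $C$ is defined over $\cO_K$, and $X'$ is defined over $\kappa$.

\subsection{Invariants of the stable model}

\begin{lemma}\label{descent}
The following objects are defined over $\kappa$.
\begin{enumerate}
\item Each floor, each tie, the wild elevator, and the set of elliptic elevators in each gap.
\item Each node of $X'$ that does not lie on an elliptic elevator.
\item The class of each $L_j$ in $\Pic(C_j)$.
\item For a node as in (2), with equation $\zeta\zeta'=p^\ell\theta$ and $\theta$ a unit, the tensor $\bar\theta\,\partial_\zeta\otimes\partial_{\zeta'}$.
\item The vector $\eta\,\partial_\epsilon$ in the Lie algebra of $E$.
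\end{enumerate}
\end{lemma}

\begin{proof}
The components and nodes of $X'$ are defined over the separable closure $\kappa^s\subset k$ of $\kappa$. The Galois group permutes them, preserving genera and thicknesses.

The ties are the components of genus $2$. Their nodes have the distinct thicknesses $H_j/52$, so each tie is fixed. The floors are the components that meet ties, and $C_j$ meets exactly those $T_i$ with $|i-j|\leq1$. So each floor is fixed. Within a gap, the thickness determines the weight of a simple elevator. This proves (1) and (2).

Let $\cO'\subset\cO$ be the strict henselization of $\cO_K$. The curve $C$ has points over the fraction field of $\cO'$, so the class of $f^*\cO(1)$ is represented by a line bundle over that field. Extend it to a reflexive sheaf on the stable model. Over $\cO$, this extension differs from $x^*\cO(1)$ by a Weil divisor supported on $X'$. That divisor is defined over $\cO'$, because $\pi$ is a uniformizer of both rings. So $x^*\cO(1)$ descends to $\cO'$. It is the only extension of $f^*\cO(1)$ with its multidegree, and this multidegree is Galois invariant by (1). This proves (3).

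The tensor in (4) is independent of the choice of coordinates, and $p^\ell\in F$. For (5), the two nodes on $E$ are not smoothed modulo $\varpi^p$. So the stable model over $\cO_K/\varpi^p$ determines a two-pointed curve of genus one. Over $\cO/\varpi^p$, it becomes $(E,P^+,P^-+\epsilon)$. Eleven times the difference of the two points vanishes modulo $\varpi$, and equals $11\varpi\eta\,\partial_\epsilon$ modulo $\varpi\pi$.
\end{proof}

\begin{lemma}\label{reconstruction}
Let $k_1\subset k$ be a separably closed field containing $\ff$. Suppose that the floors, the classes $L_j$, and the attaching points of the ties and rational elevators are defined over $k_1$. Then so are the maps $x_j$.
\end{lemma}

\begin{proof}
For $x_0$ this holds by construction, since gap $1$ contains no elevators of genus one. For $j\geq1$, the pencil $|L_j|$ determines $x_j$ up to an automorphism of $\pp^1$. This automorphism is fixed by the values of $x_j$ at three rational elevators of gap $j$, and these are also values of $x_{j-1}$. We conclude by induction.
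\end{proof}

\begin{corollary}\label{separable closure}
The field $k$ is a separable closure of $\kappa$. In particular, $\kappa$ has transcendence degree $n$.
\end{corollary}

\begin{proof}
By Lemmas \ref{descent} and \ref{reconstruction}, the data (P1)--(P4) are defined over $\kappa^s$. Hence $k'\subset\kappa^s$. Lemma \ref{descent}(4), applied to a node on the wild elevator, shows that $u\in\kappa^s$. The second statement is \eqref{count}.
\end{proof}

\subsection{Absence of rational curves}

\begin{proposition}\label{rigidity}
Every $\ff$-homomorphism $\iota\colon\kappa\to k[s]_{(s)}$ that reduces to the inclusion at $s=0$ has image in $k$.
\end{proposition}

\begin{proof}
We use the notation of Section \ref{constants}, and show that $k_0=k$.

\emph{The floors.} A floor of genus at least $24$ gives a $\kappa$-point of $M_{h_j}$. A floor of genus one, together with the attaching points of eleven rational elevators in the gap below it, gives a $\kappa$-point of $M_{1,11}$. These points are generic, and $k$ is separable over the corresponding function fields, by construction and by Lemma \ref{blocks}(2). They are constant by Lemmas \ref{constant lemma}(b) and \ref{blocks}(1).

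Now Lemmas \ref{constant lemma}(a) and \ref{descent} show that the classes $L_j$ are constant, and that so are all attaching points other than those of elliptic elevators. By Lemma \ref{reconstruction}, the maps $x_j$ are constant.

\emph{The ties and the wild elevator.} For a tie, the pair $(Z_e,\tau)$ is constant by Lemmas \ref{constant lemma}(b) and \ref{blocks}(1),(5). Its three marked points are then constant by Lemma \ref{constant lemma}(a). The point of $X_1(11)$ given by the wild elevator is constant by Lemma \ref{constant lemma}(a) as well.

\emph{The elliptic elevators.} The Galois group may permute these, so we argue as Mumford does for zero-cycles \cite{Mum}. Suppose that gap $j$ contains $r>0$ of them. Let $k_1\subset k_0$ be the separable closure of the field of definition of $x_{j-1}$, and consider the surface $\Sigma=X_1(11)\times C_{j-1}$ over $k_1$. The moduli and upper attaching points of the $r$ elevators form a point of the Hilbert scheme $\Sigma^{[r]}$ over $\kappa k_0$. By (P3) and (P4), this point is generic and $k$ is separable over $k_1(\Sigma^{[r]})$.

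The surface $\Sigma$ has a non-zero $2$-form. Its $r$-fold external product gives a canonical form on $\Sigma^{[r]}$, because the Hilbert--Chow morphism is crepant when $p\neq2$ \cite[\S7.4]{BK}. By Lemma \ref{constant lemma}(b), the point of $\Sigma^{[r]}$ is constant. Since $k_0$ is separably closed, each of the $r$ distinct points of $\Sigma$ is constant.

We have now shown that $k'\subset k_0$.

\emph{The scale.} For a simple elevator of weight $w$ in gap $j$, the equations \eqref{gluing} at its two nodes give
$$\bar u_e^{\,2w}\in(c_{C_j}/c_{C_{j-1}})\,k'^* .$$
We apply this in gap $j^*$ to the wild elevator and to the rational elevator $e$ of weight $3$. With $\theta=\bar u_e^{\,2}$, we find $\theta^3\in u^{22p}k'^*$. Substituting \eqref{artin-schreier}, we obtain
\begin{equation}\label{last curve}
\theta^3=a\,(\beta\eta^p+11\eta)^{22p}\qquad\text{with }a\in k'^* .
\end{equation}
This is a cyclic triple cover of the $\eta$-line, totally ramified over at least $p$ points. Its smooth projective model has genus at least $p-2$, and is defined over $k'$.

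The coordinates on the branches of $X'$ and the vector $\partial_\epsilon$ are defined over $k'\subset k_0$. So Lemma \ref{descent}(4),(5) shows that $\theta$ and $\eta$ lie in $\kappa k_0$. By Lemma \ref{constant lemma}(a) applied to \eqref{last curve}, the element $\eta$ is constant. By \eqref{artin-schreier}, so is $u$. Hence $k_0=k$.
\end{proof}

\subsection{Proof of Theorem \ref{index theorem}}
If $g\leq3d/2-3$, then $V_{d,g}$ dominates $M_g$, which is of general type. In this case there is no dominant map $\rho$.

Assume that $g>3d/2-3$, and that the generic fiber of $\rho$ has a closed point of degree prime to $p$. Then there are a dense open set $U\subset V_{d,g}$ and a subvariety $U'$ of the domain of $\rho$ such that $U'\to U$ is finite \'etale of degree prime to $p$. Identify $\cc$ with an algebraic closure of $W(\ff)[1/p]$. Choose a floor diagram by Lemma \ref{numerics}. Take $F$ so large that $\rho$, $U$ and $U'$ are defined over it and that Chapter \ref{local geometry} applies. Proposition \ref{smoothing} gives a map $f\colon C\to\pp^2$ over $\cK$.

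Let $\cH$ be the space of maps of degree $d$ to $\pp^2$ from smooth automorphism-free curves of genus $g$ that are birational onto their image. A general member of any component of $\cH$ has nodal image \cite{AC,Zar}. So $\cH$ is irreducible and birational to $V_{d,g}$. Let $Y$ be the closure of its image in the universal Picard variety. The fibers of $\cH\to Y$ are unions of free $\PGL_3$-orbits, so $\dim Y\leq n$.

By Corollary \ref{separable closure}, we have $\dim Y=n$, and $y=(C,f^*\cO(1))$ maps to the generic point of $Y$. The orbit of $f$ is therefore dense in the $F$-variety $\cH$. After composing $f$ with a general element of $\PGL_3(\cK)$, we may assume that $f(C)\in U(\cK)$.

The fiber of $U'$ over this point contains a point defined over an extension $\cK'/\cK$ of degree prime to $p$. Thus $y$ satisfies both hypotheses of Lemma \ref{limit}. Its conclusion contradicts Proposition \ref{rigidity}. \qed

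\section{Applications}

\subsection{Stable irrationality}
A variety $V$ is \emph{retract rational} if some dominant rational map $\pp^M\dashrightarrow V$ has a rational section. Stably rational varieties have this property. A rational section is a point of degree one on the generic fiber, so Theorem \ref{index theorem} gives the following statement, which contains Theorem \ref{main theorem}.

\begin{corollary}\label{retract}
For $d$ sufficiently large and $22\leq g\leq d^2/103$, the Severi variety $V_{d,g}$ is not retract rational.
\end{corollary}

The map $V_{d,g}\dashrightarrow Y$ factors through the rational quotient $V_{d,g}/\PGL_3$, and so does the map to $M_g$. Hence the proof of Theorem \ref{index theorem} applies without change to this quotient. In the same range, the moduli space of nodal plane curves up to projective equivalence is therefore not retract rational either.

\subsection{Degrees of parametrizations}
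Applying Theorem \ref{index theorem} to all admissible primes at once and using the prime number theorem, we obtain the following.

\begin{corollary}
In the range of Corollary \ref{retract}, the degree of any dominant rational map $\pp^{3d+g-1}\dashrightarrow V_{d,g}$ is divisible by
$$\prod_{p_0\leq p\leq d/1000}p=e^{(1+o(1))\,d/1000}.$$
\end{corollary}

We expect that no such map exists, but our method does not prove this. Lemma \ref{constant lemma}(b) rules out only separable families of rational curves, and a variety of general type may be inseparably uniruled. We have not tried to optimize the constant $103$ or to compute $d_0$ and $p_0$. The rationality of $V_{d,g}$ remains undecided for $d^2/103<g<(d^2-6d+3)/3$.

\begin{thebibliography}{SOS89}

\bibitem[AC81]{AC} E.~Arbarello and M.~Cornalba, \emph{Footnotes to a paper of Beniamino Segre}, Math. Ann. \textbf{256} (1981), 341--362.

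\bibitem[BG26]{BG} B.~Bakker and S.~Grushevsky, \emph{The asymptotic slopes of $\overline{\mathcal M}_g$ and $\overline{\mathcal A}_g$}, arXiv:2612.02343.

\bibitem[BK05]{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. \textbf{231}, Birkh\"auser, 2005.

\bibitem[BM07]{BM} E.~Brugall\'e and G.~Mikhalkin, \emph{Enumeration of curves via floor diagrams}, C. R. Math. Acad. Sci. Paris \textbf{345} (2007), 329--334.

\bibitem[CH98]{CH} L.~Caporaso and J.~Harris, \emph{Counting plane curves of any genus}, Invent. Math. \textbf{131} (1998), 345--392.

\bibitem[EH87]{EH} D.~Eisenbud and J.~Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\geq23$}, Invent. Math. \textbf{90} (1987), 359--387.

\bibitem[FJP20]{FJP} G.~Farkas, D.~Jensen and S.~Payne, \emph{The Kodaira dimensions of $\overline{\mathcal M}_{22}$ and $\overline{\mathcal M}_{23}$}, arXiv:2005.00622.

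\bibitem[Fed07]{Fed} M.~Fedorchuk, \emph{Linear sections of the Severi variety and moduli of curves}, arXiv:0710.1623.

\bibitem[Gri94]{Gri} V.~Gritsenko, \emph{Irrationality of the moduli spaces of polarized abelian surfaces}, Internat. Math. Res. Notices (1994), no.~6, 235--243.

\bibitem[HS99]{HS} D.~Harbater and K.~Stevenson, \emph{Patching and thickening problems}, J. Algebra \textbf{212} (1999), 272--304.

\bibitem[Har86]{Har} J.~Harris, \emph{On the Severi problem}, Invent. Math. \textbf{84} (1986), 445--461.

\bibitem[HM82]{HM} J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982), 23--88.

\bibitem[Kol95]{Kol95} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[Kol04]{Kol04} J.~Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. \textbf{40} (2004), 689--708.

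\bibitem[Mum69]{Mum} D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. \textbf{9} (1969), 195--204.

\bibitem[SOS89]{SOS} T.~Sekiguchi, F.~Oort and N.~Suwa, \emph{On the deformation of Artin--Schreier to Kummer}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989), 345--375.

\bibitem[Spe14]{Spe} D.~Speyer, \emph{Parameterizing tropical curves I: Curves of genus zero and one}, Algebra Number Theory \textbf{8} (2014), 963--998.

\bibitem[Tot16]{Tot} B.~Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. \textbf{29} (2016), 883--891.

\bibitem[Tre89]{Tre} R.~Treger, \emph{Plane curves with nodes}, Canad. J. Math. \textbf{41} (1989), 193--212.

\bibitem[Ver11]{Ver} A.~Verra, \emph{Rational parametrizations of moduli spaces of curves}, arXiv:1112.6095.

\bibitem[Zar82]{Zar} O.~Zariski, \emph{Dimension-theoretic characterization of maximal irreducible algebraic systems of plane nodal curves of a given order $n$ and with a given number $d$ of nodes}, Amer. J. Math. \textbf{104} (1982), 209--226.

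\end{thebibliography}

\end{document}
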